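# The classification of isotrivial Lagrangian fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isotrivial Lagrangian fibration of a projective hyper-Kähler manifold is birational to the fibration that an isotrivial elliptic surface induces on a Hilbert scheme or a generalized Kummer variety. Kim, Laza and Martin obtained this for fibrations of type A with a rational section. We remove both hypotheses, in every dimension. We also treat singular total spaces. On an irreducible symplectic variety of dimension at least 10, the Jacobian of an isotrivial Lagrangian fibration is birational to a finite quotient of an abelian variety or of a power of a K3 surface. We construct exceptions in dimensions 4, 6 and 8.

## 1. Introduction

A Lagrangian fibration of a compact hyper-Kähler manifold either has maximal variation or is isotrivial [Bak]. Two constructions give isotrivial examples. An isotrivial genus one fibration $S\to\mathbb P^1$ of a K3 surface induces $S^{[n]}\to\mathbb P^n$, and a surjection from an abelian surface $A$ to an elliptic curve induces $\mathrm{Kum}_n(A)\to\mathbb P^n$. Following Kim–Laza–Martin [KLM], we call these *$\mathrm{K3}^{[n]}$-fibrations* and *$\mathrm{Kum}_n$-fibrations*.

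It is shown in [KLM] that the cover of the base which trivializes the monodromy is either birational to an abelian variety (type A) or of general type (type B). Their classification theorem [KLM, Thm. 1.6] says that a type A fibration with a rational section is birational to one of the two examples. Our main result needs neither assumption.

**Theorem 1.1.** *Let $\pi:X\to B$ be an isotrivial Lagrangian fibration of a projective hyper-Kähler $2n$-fold. Then $\pi$ is birational to a $\mathrm{K3}^{[n]}$-fibration or to a $\mathrm{Kum}_n$-fibration.*

The proof uses two recent general theorems on Lagrangian fibrations of hyper-Kähler manifolds. The base is $\mathbb P^n$, by [OAI] (by [Hwa] if it is assumed smooth). There are no multiple fibers in codimension one, by [KOS, Thm. 1.1] or [KV].

A degenerate twistor deformation makes $X$ projective without changing the fibers (see [KLM, §1]), and birational hyper-Kähler manifolds are deformation equivalent by Huybrechts' theorem. So we can answer the question of [KLM] about O'Grady's manifolds.

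**Corollary 1.2.** *A compact hyper-Kähler manifold with an isotrivial Lagrangian fibration is of $\mathrm{K3}^{[n]}$ or $\mathrm{Kum}_n$ type. In particular, manifolds of type OG6 and OG10 have no such fibration.* ∎

Part of the argument works for singular $X$. Let $F$ be the smooth fiber, $G\subset\operatorname{Aut}_0F$ the monodromy group, and $Y\to B$ the normal $G$-cover trivializing the monodromy. Generically, $X$ is a torsor under its *Jacobian* $(F\times Y)/G\to B$.

**Theorem 1.3.** *Let $\pi:X\to B$ be an isotrivial Lagrangian fibration of a primitive symplectic variety of dimension $2n$. One of the following holds.*

- *(A) $Y$ is an abelian torsor.*
- *(B) There is an isotrivial elliptic K3 surface $S\to\mathbb P^1$ such that the Jacobian is birational to a finite quotient of $S^n\to(\mathbb P^1)^n$.*
- *(E) $Y$ is not an abelian torsor, and $G$ contains two non-commuting reflections of order at least 3.*

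*If $X$ is irreducible symplectic and (E) holds, then $n\le4$, and the monodromies around divisors generate one of the Shephard–Todd groups $G_4,G_5,G_8$ ($n=2$), $G_{25},G_{26}$ ($n=3$), $G_{32}$ ($n=4$).*

The bound on $n$ is sharp.

**Theorem 1.4.** *For $n=2,3,4$ there is an irreducible symplectic variety with an isotrivial Lagrangian fibration over $\mathbb P^n$ which satisfies (E), and neither (A) nor (B).*

Theorems 1.3 and 1.4 do not use [OAI], [KOS] or [KV]. We do not classify the singular varieties in case (E).

Section 2 shows that the action coordinates of $\pi$ are locally finite maps on $Y$. Section 3 deduces that $Y$ splits when their ramification is in orthogonal directions, and obtains Theorem 1.4 from the parabolic case of Deligne–Mostow theory [Loo, CHL]. The main difficulty in Theorem 1.1 is to show that case (E) never has a smooth total space, whatever the torsor. Section 4 does this by computing characteristic numbers from the singular fibers in codimension two. This extends the method of Sawon [Saw], who compared the fibers in codimension one with $\sqrt{\operatorname{td}}$ and with Guan's bounds. The local cones and their weights are familiar from the study of Coulomb branches; see for instance [AM]. Section 5 determines the fiber and the torsor in the remaining cases.

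### Notation and conventions

Symplectic varieties and bases of fibrations are normal and projective. A symplectic variety $(X,\sigma)$ is *primitive* if $H^1(X,\mathcal O_X)=0$ and $\sigma$ spans the reflexive 2-forms. It is *irreducible* if $\sigma$ generates the algebra of reflexive forms on every quasi-étale cover. Quasi-étale means finite and étale in codimension one. A *reflection* is an automorphism of finite order fixing a divisor. The *root line* of a linear reflection $s$ is the image of $1-s$. We write $e$ for the Euler number and $\omega=e^{2\pi i/3}$.

## 2. Action coordinates on the monodromy cover

In this section $X$ is primitive symplectic. By [Schw, Thm. 3], the general fiber of $\pi$ is an abelian variety in $X_{\rm reg}$, every component of every fiber is Lagrangian, and $B$ is $\mathbb Q$-factorial and klt of Picard number one. Write $F=V/\Lambda$ and $q:Y\to B$.

The generic fiber is a torsor of some finite order $l$ under the Jacobian, so it is induced from a torsor under the $l$-torsion. Hence there is a normal Galois cover $\hat Y\to Y\to B$, with group $\hat G\subset F[l]\rtimes G$, such that over a dense open subset of $B$
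$$X=(F\times\hat Y)/\hat G .$$
The action is diagonal, and affine on $F$.

The form $\sigma$ is holomorphic on smooth models of $F\times\hat Y$. Its Künneth component on $F$ vanishes because the fibers are Lagrangian. Its component on $\hat Y$ descends to a resolution of $B$, which has no holomorphic 2-forms since $X$ is primitive. Thus, for linear coordinates $x_j$ on $V$,
$$\sigma=\sum dx_j\wedge\eta_j .$$
Here $\eta=(\eta_j)$ is a $G$-equivariant $V^*$-valued 1-form, holomorphic on a resolution of $Y$, with $\det\eta=\eta_1\wedge\dots\wedge\eta_n\ne0$.

**Lemma 2.1.** *The $G$-module $V$ is irreducible. At every $y\in Y$, the form $\eta$ has a holomorphic primitive $a:(Y,y)\to(V^*,0)$, which is finite and $G_y$-equivariant.*

*Proof.* Each $\varphi\in\operatorname{End}_GV$ gives a reflexive form $\sum\varphi(dx)_j\wedge\eta_j$ on $X$. So $\operatorname{End}_GV=\mathbb C$.

Let $A$ be the smallest quotient of the Albanese variety of a resolution of $Y$ to which $\eta$ descends. A subvariety on which $\eta$ vanishes is contracted in $A$, since $\eta$ vanishes on the abelian subvariety it generates. Let $C$ be a curve in a resolution of $\hat Y$ lying over a point $b\in B$. In the graph of the rational map to $X$, some subvariety dominates $F\times C$ and maps into $\pi^{-1}(b)$. This fiber is Lagrangian and pullback of reflexive forms is functorial [Keb], so $\eta|_C=0$. Hence $Y\to A$ is a morphism, and $a$ exists.

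Take the coordinates orthonormal for a $G$-invariant metric. The semipositive form $\Theta=i\sum\eta_j\wedge\bar\eta_j$ comes from $A$ and defines a class in $H^2(Y,\mathbb R)^G=H^2(B,\mathbb R)$. This space is a line, because $B$ has rational singularities, no 2-forms and Picard number one. As $\Theta^n\neq0$, the class is a positive multiple of an ample class. So $\int_W\Theta^{\dim W}>0$ for every subvariety $W$, and $a|_W$ is generically an immersion. By Noetherian induction, $a$ is an immersion on each stratum of a stratification of $Y$. Its fibers are therefore discrete. ∎

**Lemma 2.2.** *Let $D\subset Y$ be a prime divisor with inertia group of order $m$, and let $k-1$ be the order of $\det\eta$ along $D$. If $m=1$ then $k=1$. Otherwise the inertia group acts on $V$ by reflections, $m\in\{2,3,4,6\}$ and $k\in\{1,m-1\}$. In that case there are coordinates at a general point of $D$, and linear coordinates on $V^*$, with*
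$$D=\{t=0\},\qquad q=(t^m,s_2,\dots,s_n),\qquad a=(t^k,s_2,\dots,s_n).$$

*Proof.* Let $u$ be a local equation of $q(D)$. The measure $\pi_*(\sigma^n\wedge\bar\sigma^n)$ is a multiple of $|\det\eta|^2$, so its density is comparable to $|u|^{2k/m-2}$. A component of $\pi^{-1}(q(D))$ of multiplicity $l$ contributes at least a constant times $|u|^{2/l-2}$. Hence $k\le m$.

Let $m>1$. As $a$ is finite and equivariant, the inertia group fixes a hyperplane containing $a(D)$. Since $a|_D$ is generically an immersion, this gives the normal form. The action on $V$ is faithful, so $\gcd(k,m)=1$. The root line defines an elliptic curve in $F$, the *root curve*, on which $\mu_m$ acts faithfully. ∎

Put $\kappa=1-k/m$. Writing $D_i$ for the branch divisors of $q$, the form $\det\eta$ gives
$$K_B+\sum\kappa_iD_i\sim_{\mathbb Q}0. \tag{2.3}$$
Let $E$ be the root curve. By Kodaira's table, the minimal elliptic model of $(E\times\text{disc})/\mu_m$ has Euler number $12\kappa$, and $dx\wedge d(t^k)$ is symplectic on it. We call it the *Kodaira surface* of $D$. We call $D$ *special* if $k>1$, that is, if the central fiber has type II, III or IV. The special divisors are exactly the ramification divisors of the maps $a$.

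**Lemma 2.4.** *Suppose that $a:(Y,y)\to(\mathbb C^n,0)$ is unramified outside $a_1\cdots a_n=0$. Then each $\{a_i=0\}$ is irreducible, and there is a quasi-étale Galois cover $(\mathbb C^n,0)\to(Y,y)$ on which $a_i=t_i^{k_i}$.*

*Proof.* The cover $a$ is the toric cover given by a sublattice of $\mathbb Z^n$ of finite index. Take $k_i$ minimal such that this sublattice contains $k_ie_i$. ∎

## 3. Fibrations of symplectic varieties

Let $N\lhd G$ be generated by the inertia groups of the special divisors.

### 3.1. Splitting of the monodromy cover

**Proposition 3.1.** *Suppose that $N$ is abelian and nontrivial, and let $\mathbb D$ be the disc.*

1. *There is a discrete group $\Gamma\subset\operatorname{Aut}(\mathbb D)^n\rtimes\mathfrak S_n$ with a surjection to $G$ whose kernel acts freely in codimension one and has quotient $Y$. In a suitable basis, $\eta_i$ is pulled back from the $i$-th factor.*
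2. *Let $\Gamma_i\subset\Gamma$ consist of the elements acting on the $i$-th factor only. Then $T_i=\mathbb D/\Gamma_i\cong\mathbb P^1$ and $\sum_{t\in T_i}\kappa_t=2$. The group $\bar\Gamma=\Gamma/\prod\Gamma_i$ is finite, and $B=(\prod T_i)/\bar\Gamma$.*

*Proof.* The root lines of the special divisors are pairwise equal or orthogonal. By irreducibility they are the axes of a basis, permuted transitively by $G$. On each special divisor some $a_i$ is constant, so Lemma 2.4 applies at every point of $Y$.

Choose a special divisor $D$ belonging to the $i$-th axis. The local primitives of $\eta_i$ that vanish on $D$ glue to a function $a_i$ near $D$. By Lemma 2.4, its zero set in a small neighborhood is exactly $D$. Its nearby level sets are therefore compact divisors. They fill an open set and are contracted in the smallest Albanese quotient to which $\eta_i$ descends. So the image of $Y$ in that quotient is a curve. Stein factorization gives a fibration $\phi_i:Y\to C_i$ from whose base $\eta_i$ is pulled back.

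By Lemma 2.4 the fibers of $\phi_i$ are locally irreducible, hence irreducible. Make $C_i$ an orbifold using their multiplicities. The functions $t_i$ of Lemma 2.4 are then orbifold coordinates, so $Y\to\prod C_i$ is a finite orbifold covering. Each $C_i$ is hyperbolic, since $\eta_i$ is a holomorphic orbifold 1-form with a zero. The group $G$ permutes the $\phi_i$, and its lifts to $\mathbb D^n$ form the group $\Gamma$. This proves (1), and shows that $\prod\Gamma_i$ has finite index in $\Gamma$.

The inertia group of a divisor $\{z_i=\text{const}\}$ lies in $\Gamma_i$. So $\eta_i$ gives $K_{T_i}+\sum\kappa_t\,t\sim_{\mathbb Q}0$. By Lemma 2.2 all $\kappa_t$ are nonnegative, and one is positive. This proves (2). ∎

*Proof of Theorem 1.3.* If $N=1$, the maps $a$ are étale by purity. Then $Y$ is smooth and projective with trivial tangent bundle, which is (A).

Suppose that $N\ne1$ is abelian. Let $E_i\subset F$ be the root curves of the axes, and $K=\ker(\prod E_i\to F)$. The minimal model $S_i$ of $(E_i\times\mathbb D)/\Gamma_i$ is an elliptic surface over $\mathbb P^1$ with a section and Euler number $12\sum\kappa_t=24$. So it is a K3 surface, and $\Gamma$ permutes the $S_i$ transitively. For $\gamma\in\Gamma_i$ we have $(\gamma-1)K\subset K\cap E_i=0$. Hence $K\rtimes\bar\Gamma$ acts on $\prod S_i$, with quotient birational to $(F\times Y)/G$. This is (B).

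If $N$ is not abelian, then (E) holds. Indeed, special divisors have $m\geq 3$, and $\det\eta$ cannot vanish on a divisor of an abelian torsor. Assume also that $X$ is irreducible symplectic, and let $G_0$ be generated by all inertia groups of divisors. As $\pi$ is equidimensional, $Y/G_0\to B$ induces a quasi-étale cover of $X$. Lemma 2.1 for this cover shows that $G_0$ is irreducible.

In a monomial group, reflections of order at least 3 are diagonal and commute. So the reflection group $G_0$ is primitive. The conjugates of a special root curve generate $F$, so $V$ is defined over $\mathbb Q(i)$ or $\mathbb Q(\omega)$. In the Shephard–Todd list, the primitive groups over these fields with a reflection of order at least 3 are the six stated. ∎

### 3.2. The exceptional examples

The compactification step below follows the method of [Sac, LLX].

*Proof of Theorem 1.4.* For $n=2,3,4$ respectively, take
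$$(\nu_0,\dots,\nu_{n+1})=\tfrac16(1,1,1,3),\quad\tfrac16(1,1,1,1,2),\quad\tfrac16(1,1,1,1,1,1).$$
Since $\sum\nu_i=1$, the integrals $\int_{z_{j-1}}^{z_j}\prod_i(z_i-\zeta)^{-\nu_i}d\zeta$ are multivalued functions on the complement of the hyperplanes $z_i=z_j$ in $\mathbb P^n=\mathbb P(\mathbb C^{n+2}/\text{diagonal})$. We use the following facts from [Loo, §1].

- They define a local isomorphism to an affine hyperplane in $\mathbb C^{n+1}$.
- Their $\mathbb Z[\omega]$-span is monodromy invariant, and the linear monodromy preserves a positive definite Hermitian form.
- Near a general point of $z_i=z_j$, there are affine coordinates of the form $(u^{1-\nu_i-\nu_j},s_2,\dots,s_n)$.

So the linear monodromy $G$ is finite and preserves a lattice $\Lambda$ in the space $V$ of affine functions modulo constants. Put $F=V/\Lambda$. Let $Y\to\mathbb P^n$ be the $G$-cover and $\eta$ the differential of the affine coordinates. The integrals have regular singularities. They stay bounded near the hyperplanes, since every proper partial sum of the $\nu_i$ is less than 1. Hence $\eta$ is holomorphic on a resolution of $Y$. In particular $V^G=0$, as $\mathbb P^n$ has no 1-forms.

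Put $\sigma=\sum dx_j\wedge\eta_j$. The exponents $1-\nu_i-\nu_j$ lie in $\{\frac23,\frac12,\frac13\}$. So near a general point of each hyperplane, $(F\times Y)/G$ has the smooth symplectic model $(S\times A\times\text{ball})/(E\cap A)$. Here $S$ is the Kodaira surface, $E$ the root curve and $A$ its orthogonal complement.

By [HX, Thm. 2.12], a resolution of $(F\times Y)/G$ has a good minimal model $X\to\mathbb P^n$. The divisor of $\sigma^n$ on $X$ is effective, vertical and relatively semiample. It is thus the pullback of an effective, relatively ample $\mathbb Q$-divisor on a birational model of $\mathbb P^n$. Pluricanonical forms are bimeromorphic invariants, so the local models show that this divisor is exceptional over $\mathbb P^n$. It vanishes by the negativity lemma. Hence $X$ is symplectic. Being terminal, it agrees in codimension one with the local models, which have sections.

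It follows that every quasi-étale cover $X'\to X$ has connected fibers over $\mathbb P^n$. Since $V^G=0$, it has no 1-forms. By the decomposition theorem [HP], we may take $X'$ to be a product of irreducible symplectic varieties. The pullback of $\mathcal O(1)$ is then an exterior product, so the Lagrangian fibration is a product of Lagrangian fibrations. Its base is $\mathbb P^n$, so there is one factor. Thus $X$ is irreducible symplectic.

The three hyperplanes through $\{z_0=z_1=z_2\}$ are special. In Proposition 3.1, at most two special branches pass through a general point of a subvariety of codimension two. So $N$ is not abelian and (E) holds. This excludes (A). It also excludes (B), where the monodromy is monomial. ∎

## 4. Singular fibers and characteristic numbers

From now on $X$ is a hyper-Kähler manifold, $n\ge2$ and $B=\mathbb P^n$. By purity, $\hat G$ is generated by inertia groups of divisors, and so is the stabilizer of each point of $\hat Y$. The goal of this section is to exclude case (E).

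### 4.1. Local structure

**Lemma 4.1.** *The inertia group of a divisor of $\hat Y$ has a fixed point on $F$. In particular, $\hat Y\to Y$ is quasi-étale.*

*Proof.* Let $g$ be a generator and $E$ its root curve, with $E=0$ if $g$ is a translation. It acts on $F/E$ by a translation of some order $l$. Let $U\subset B$ be a small ball at a general point of the divisor $\{u=0\}$ below. The meromorphic map from the manifold $X_U$ to the torus $(F/E)/\langle g\rangle$ is holomorphic. The étale cover $F/E$ pulls back to the cover of $X_U$ defined by $u^{1/l}$, so $l$ divides the multiplicity of the fiber. By [KOS, KV], $l=1$. Thus $g$ preserves $E$, and has a fixed point on it. ∎

Let $y\in Y$ lie over $b$. Write $V=V_1\oplus V^{G_y}$, and let $F_1,A\subset F$ be the corresponding abelian subvarieties. Split $x=(x',x'')$ and $a=(a',a'')$ accordingly. The *rank* of $b$ is $r=\dim V_1$. Since $a$ is finite, the points of rank at least $r$ have codimension at least $r$. The next lemma uses Hamiltonian vector fields as in [HO]; for $r=1$ see also [KLM, §4].

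**Lemma 4.2.** *There is a neighborhood $U=U'\times U''$ of $b$, with $\dim U'=r$, such that*
$$X_U\cong(Z\times A\times U'')/(F_1\cap A).$$
*Here $Z\to U'$ is a projective Lagrangian fibration of a symplectic manifold, with general fiber $F_1$. If $r\le2$, a circle acts on $Z$, fixing $x'$ and rotating $a'$. If $a'$ is given weight 1, then $U'$ has coordinates $u_i$ of weights $w_i>1$.*

*Proof.* By Lemma 4.1, the stabilizer in $\hat G$ acts trivially on $F/F_1$. So $(x'',a'')$ defines a holomorphic map $X_U\to F/F_1\times\mathbb C^{n-r}$. The vector fields $\sigma$-dual to $da''_j$ and $dx''_j$ are holomorphic. Generically they are $\pm\partial/\partial x''_j$ and $\pm\partial/\partial a''_j$. They commute, and their flows give the decomposition, with $Z$ a fiber of this map.

The map $a'$ is branched only over linear hyperplanes, so a finite cover of the group of scalar rotations lifts. If $r=1$, then $Z$ is the Kodaira surface, and the action extends to it by minimality. If $r=2$, the generating holomorphic vector field therefore extends over the points of rank 1, and then everywhere by Hartogs' theorem.

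Linearize the action on $U'$. By Lemma 2.2, the gradient $\partial u_i/\partial a'$ is holomorphic on $Y$. It is nonzero, has weight $w_i-1$, and vanishes at $y$ since $V_1^{G_y}=0$. So $w_i>1$. ∎

We may regard $Z$ as the germ of a smooth $\mathbb C^*$-variety projective over $\mathbb C^r$. Indeed, $H^1(Z,\mathbb Z)=0$ since $V_1^{G_y}=0$. So the orbit of a relatively ample line bundle lies in an affine space under $H^1(Z,\mathcal O)$, and averaging gives an invariant one. Eigensections of a linearized power embed $Z$ in $U'\times\mathbb P^M$ with weighted homogeneous equations.

### 4.2. Localization

Fix a $G$-invariant polarization $\theta$ of $F$, of degree $d=\theta^n/n!$. Let $L=\pi^*\mathcal O(1)$. Choose $h\in H^2(X,\mathbb Q)$ with $h|_F=\theta$, isotropic for the Beauville–Bogomolov form. For a characteristic class $\varphi\in H^{4r}(X)$, put
$$I(\varphi)=\frac1{d\,(n-r)!}\int_X\varphi\, h^{n-r}L^{n-r}.$$
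Let $r\in\{1,2\}$, and let $\Pi\subset B$ be a general linear subspace of dimension $r$. For each point $p\in\Pi$ of rank $r$, let $d_p$ be the degree of $\theta|_{F_1}$, and set
$$e_p=e(Z),\qquad t_p=\prod_{i=1}^r\Big(1-\frac1{w_i}\Big).$$

**Proposition 4.3.** *We have $I(c_{2r})=\sum_pe_p/d_p$ and $I(\operatorname{td}_{2r})=\sum_pt_p/d_p$. For $r=2$, we also have $\sum_pt_p=\binom{n+1}2$.*

*Proof.* (Step 1: reduction to $Z$.) Over the points of rank 0, the coordinates $(x,a)$ give $T_X$ a flat connection. On each Kodaira surface, choose a connection equal to the flat one outside a thin neighborhood of the central fiber. Make it invariant under the compact group of automorphisms that are affine in $x$ and rotate $a$. By Lemma 4.2, these choices define a connection $\nabla$ on $T_X$ away from a small neighborhood of the points of rank at least 2. Its curvature is locally pulled back from a complex surface. Near a point $p$ of rank 2, it comes from a circle-invariant connection on a collar of $Z$, which we extend invariantly over $Z$.

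On $\pi^{-1}(\Pi)$, the form $\varphi(\nabla)$ now vanishes away from the points $p$. Near $p$ it is the pullback of a compactly supported top form on $Z$, whose integral we call $\varphi(Z)$. Since $\int_A\theta^{n-r}/|F_1\cap A|=(n-r)!\,d/d_p$, we get
$$I(\varphi)=\sum_p\varphi(Z)/d_p .$$

(Step 2: the local numbers.) Apply the equivariant localization formula on the preimage in $Z$ of a closed invariant ball. The boundary term is built from the equivariant form $\varphi^{\rm eq}(\nabla)$ and an invariant 1-form, which we may pull back from the base. Boundary points have rank less than $r$. So by Lemma 4.2 this term is locally pulled back along a map with positive-dimensional fibers, and it integrates to zero. Therefore
$$\int_Z\varphi^{\rm eq}(\nabla)=\sum_M\int_M\frac{\varphi^{\rm eq}}{c_{\rm top}^{\rm eq}(N_M)},$$
summed over the fixed components $M$. For $\varphi=c_{2r}$ this gives $\sum e(M)=e(Z)$.

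For the Todd class, apply equivariant Riemann–Roch to the Koszul complex of $u_1,\dots,u_r$ on $Z$. Its Euler characteristic is the character $\prod(1-\xi^{w_i})$ times the right hand side above. On the other hand, Matsushita's theorem, in the local form of [Schn], identifies the $j$-th direct image of $\mathcal O_Z$ with $\Omega^j_{U'}$. For $j=1$ the map contracts $\theta$ with the $\sigma$-dual of a 1-form, so it lowers weights by 1. The others are its exterior powers. The Euler characteristic is thus $\prod(1-\xi^{w_i-1})$. Dividing and letting $\xi\to1$ gives $\operatorname{td}_{2r}(Z)=t_p$.

(Step 3: the sum of the $t_p$.) By Lemma 2.2, the fields $\partial/\partial a_j$ define a holomorphic map $V^*\otimes\mathcal O_Y\to q^*T_B$. Its kernel at $y$ is $V_1^*$. Restrict it to a hyperplane $W\subset V^*$ containing no root line. On the normal surface $q^{-1}(\Pi)$ it then degenerates exactly at the points of rank 2. The degeneracy scheme is $\partial_vu_1=\partial_vu_2=0$, where $v$ spans $W\cap V_1^*$. These equations have weights $w_i-1$, while $u_1=u_2=0$ has length $|G_y|$. So the length is $|G_y|\,t_p$. Porteous' formula gives $\sum t_p=c_2(T_B)\cdot\Pi$. ∎

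Put $\tau=I(\operatorname{td}_2)$, and let $\delta_i$ be the degree of $\theta$ on a root curve of $D_i$. The case $r=1$ and (2.3) give
$$\tau=\sum_i\frac{\kappa_i\deg D_i}{\delta_i},\qquad\sum_i\kappa_i\deg D_i=n+1. \tag{4.4}$$

By the Fujiki relations, $\int_X\varphi\, e^{h+sL}=d\,I(\varphi)\,s^{n-r}/(n-r)!$. Nieper-Wißkirchen [Nie] proved that $\int_X\sqrt{\operatorname{td}}\,e^\alpha$ is a constant times the $n$-th power of an affine function of the Beauville–Bogomolov square of $\alpha$. For $\alpha=h+sL$ it therefore equals $d(s+\tau/2)^n/n!$. The component of $\sqrt{\operatorname{td}}$ in $H^8$ is
$$\frac{7c_2^2-4c_4}{5760}=\frac{1008\operatorname{td}_4-c_4}{3456}.$$
Comparing coefficients of $s^{n-2}$ gives
$$1008\,I(\operatorname{td}_4)-I(c_4)=432\,\tau^2. \tag{4.5}$$
For $n=2$ this reads $432\,d\tau^2=3024-e(X)$. Guan's bounds [Gua] give $e(X)\le324$, so
$$d\tau^2\ge25/4\qquad(n=2). \tag{4.6}$$

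### 4.3. Points of rank two

The reflection subgroups of rank 2 in $G_{25}$ and $G_{32}$ are $\mu_3\times\mu_3$ and $G_4$. In $G_{26}$ there are also $\mu_2\times\mu_3$, $\mathfrak S_3$ and $G(3,1,2)$. This follows from the tables of parabolic subgroups [OT, App. C].

**Proposition 4.7.** *Let $p$ be a point of rank 2 whose stabilizer $G_y$ is one of these five groups. Then $e_p\le144\,t_p$. Equality holds if $G_y=\mu_3\times\mu_3$ and $F_1$ is the product of its root curves. If $G_y=G_4$, the possibilities are as follows.*

| $(w_1,w_2)$ | special branches | $t_p$ | $e_p$ |
|---|---|---|---|
| $(4/3,2)$ | 1 | $1/8$ | 6 |
| $(2,2)$ | 3 | $2/8$ | 6 |
| $(2,4)$ | 1 | $3/8$ | 18 |
| $(4,6)$ | 0 | $5/8$ | 24 |

*Proof.* We compute $e(Z)$ by the birational invariance of orbifold stringy Euler numbers [Bat, Yas]. Let $\mathcal B\to U'$ be a proper birational map from a smooth Deligne–Mumford stack, over which the family extends to an $F_1$-bundle. Suppose that $\sigma^2$ vanishes to orders $k_j-1$ over the components of a simple normal crossing divisor. Then $e(Z)$ is the integral, with respect to the Euler characteristic of the coarse fiber of $\mathcal B$ over $0$, of the function
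$$e(F_1,H)\prod_j k_j^{-1},\qquad e(F_1,H)=\frac1{|H|}\sum_{gg'=g'g}e\big(F_1^{g,g'}\big).$$
Here $H$ is the stabilizer of the point, and $j$ runs over the components through it.

An affine map of $F_1$ with eigenvalues $\alpha,\beta\ne1$ has $|1-\alpha|^2|1-\beta|^2$ fixed points. Fixed loci of positive dimension have Euler number 0. We obtain:

- $e(F_1,\mu_3\times\mu_3)\le64$, with equality if $F_1$ is the product of the root curves;
- $e(F_1,\mu_2\times\mu_3)=48$ and $e(F_1,\mathfrak S_3)=12$;
- $e(F_1,H)=24$ if $H$ is generated by an element with eigenvalues $(-1,-1)$, $(i,-i)$, $(-1,-\omega)$, $(\omega,\omega)$ or $(\omega,-\omega)$.

*Abelian groups and $\mathfrak S_3$.* By Lemma 2.4 and the smoothness of $U'$, we may take $\mathcal B=[\mathbb C^2/G_y]$. In the abelian case $t_p=\kappa_1\kappa_2$ and $e_p=e(F_1,G_y)/k_1k_2$. The claims follow since $12\kappa$ equals $6$ for $m=2$ and $8/k$ for $m=3$. For $\mathfrak S_3$ the map $a$ is étale, so $t_p=1/3$ and $e_p=12$.

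For the other two groups, write $(w_1,w_2)=\lambda(p_1,p_2)$ with $p_1,p_2$ coprime integers. The monodromy $z$ along a general circle orbit has scalar linear part $e^{\pm2\pi i/\lambda}$. We will see that this scalar has order $o=3$ for $G(3,1,2)$ and $o=2$ for $G_4$. So $z$ has a fixed point on $F_1$, and has order $o$.

Let $\mathcal B$ be the stacky weighted blowup of $U'$, with roots of order $o$ along the exceptional curve and of order $m$ along each branch of the discriminant. As $\sigma^2$ has weight 2, it vanishes to order $2o/\lambda-1$ along the exceptional curve. The stabilizer of a general point of this curve is $\langle z\rangle$. On a branch it is generated by $z$ and a reflection. On an axis with $p_i>1$, which will never be a branch, it is generated by a $p_i$-th root of $z$ whose eigenvalues have ratio of order $p_i$. Thus every stabilizer is one of the cyclic groups above, except for $\mu_3\times\mu_3$ on a branch with $m=3$ when $G_y=G(3,1,2)$.

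*The group $G(3,1,2)$.* Lemma 2.4 applies, so there is exactly one branch with $m=3$. If its $k$ is 1, then $a$ is étale and $w=(3,6)$. If $k=2$, the transversal slice of $Y$ is $\mathbb C^2$ or $\mathbb C^2/\pm1$, with $a_i=t_i^2$. Then $U'$ is the quotient of $\mathbb C^2$ by a monomial reflection group of order 18 or 36 whose diagonal reflections have order 3. This group is $G(3,1,2)$ or $G(6,2,2)$, so $w=(3/2,3)$ or $(3,3)$. In the three cases,
$$e_p\le\frac{\lambda}{6}\Big(24+\frac{64}k\Big)=44,\ 14,\ 28,\qquad144\,t_p=80,\ 32,\ 64 .$$

*The group $G_4$.* Its basic invariants give a finite map $(f_4,f_6):U'\to V_1^*/G_4$, where $f_j$ has weight $j$. This map is unramified outside the discriminant, so $f_4$ and $f_6$ are reduced. It has ramification index 2 exactly along the special branches.

By finiteness, $4/w_i$ or $6/w_i$ is an integer, so $w_i\in\{\frac65,\frac43,\frac32,2,3,4,6\}$. If neither weight is 4, then $f_4$ involves both variables, which forces $w_i\in\{\frac43,2\}$. The pair $(\frac43,\frac43)$ admits no $f_6$. If one weight is 4, reducedness of $f_6$ forces the other to be 2 or 6. This gives the first column.

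If the branches have equations of weights $W_j$, then $\det\eta$ gives $\sum\kappa_jW_j=w_1+w_2-2$. Their union is not a normal crossing divisor, since $G_4$ is not abelian. For $(4/3,2)$ this leaves only a special cuspidal branch, and for $(2,2)$ only three special lines. For $(2,4)$ we may write $(f_4,f_6)=(u_2,\,u_1^3+cu_1u_2)$ with $c\ne0$, which has one curve of ramification index 2. For $(4,6)$ the map is an isomorphism. With $j$ special branches, the formula gives $e_p=\frac\lambda4(48-12j)$. ∎

### 4.4. Exclusion of the exceptional groups

**Proposition 4.8.** *Case (E) does not occur for a hyper-Kähler manifold.*

*Proof.* Here $G=G_0$ is one of the six groups of Theorem 1.3. Suppose that $n$ conjugates of a unit root of $D_i$ have Gram determinant $g_i>0$. On the product of their root curves, $\theta$ has degree $g_i\delta_i^n$. So $d\le g_i\delta_i^n$, and (4.4) gives
$$d^{1/n}\tau\le\sum_i\kappa_i\deg D_i\cdot g_i^{1/n}.$$

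($n=2$.) We can take $g_i=2/3$ for $G_4$ and $G_5$, and $g_i=1/2$ for $G_8$. So $d\tau^2\le6$, contradicting (4.6).

($n=3$.) For reflections of order 3, the roots $e_1,e_2,e_1+e_2+e_3$ give $g_i=1/3$. For those of order 2 in $G_{26}$, the roots $e_1-e_2$, $e_2-e_3$, $e_1-\omega e_2$ give $g_i=3/8$. The first kind occurs, so $d\tau^3<24$.

By Propositions 4.3 and 4.7, $I(c_4)\le144\,I(\operatorname{td}_4)$. Then (4.5) gives $I(\operatorname{td}_4)\le\tau^2/2$. The Riemann–Roch polynomial
$$\int_X\operatorname{td}\cdot e^{h+sL}=d\Big(\frac{s^3}6+\frac{\tau s^2}2+I(\operatorname{td}_4)\,s\Big)+4$$
is an odd function about the mean of its roots [Nie], [DJ, Prop. 2.1]. So it vanishes at $s=-\tau$. This yields the contradiction
$$4=d\Big(\tau I(\operatorname{td}_4)-\frac{\tau^3}3\Big)\le\frac{d\tau^3}6<4 .$$

($n=4$.) Up to scaling, the only lattice preserved by $G_{32}$ is $E_8$ with its $\mathbb Z[\omega]$-structure [Pop]. Normalize its Hermitian form so that roots have norm 3, and take for $\theta$ the polarization whose degree on a sublattice is the Hermitian determinant. Then $\delta_i=3$ and $\tau=5/3$.

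Two independent roots span $A_2\oplus A_2$ or $D_4$. These have no proper even overlattices, so they are primitive in $E_8$. Hence at a point with group $\mu_3\times\mu_3$ we have $d_p=9$ and $e_p=144\,t_p$, with $t_p\in\frac19\mathbb Z$. At a point with group $G_4$ we have $d_p=6$.

By Proposition 4.3 and (4.5),
$$\sum_p t_p=10,\qquad\sum_p\Big(\frac{1008\,t_p-e_p}{d_p}-96\,t_p\Big)=1200-960=240 .$$
In the second sum, the points with abelian group contribute 0, and the four rows of the table contribute $8,17,24,41$. Let $g$ be the sum of the integers $8t_p$ over the points with group $G_4$. Let $j$ count the points in the second and fourth rows. Then $8g+j=240$ and $0\le j\le g/2$, so $g$ is 29 or 30. But the first sum gives $10-g/8\in\frac19\mathbb Z$, so 8 divides $g$. This is a contradiction. ∎

## 5. Classification of the fibrations

By Theorem 1.3 and Proposition 4.8, we can write $B=\mathbb D^n/\Gamma$. Either we are in the situation of Proposition 3.1, or $Y$ is an abelian torsor and $\mathbb D^n=\mathbb C^n$ is its universal cover. By Lemma 4.1 and purity, $\mathbb D^n\to Y$ lifts to $\hat Y$. So $\Gamma$ acts affinely on $F$ through $\hat G$, and
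$$X\ \text{ is birational to }\ (F\times\mathbb D^n)/\Gamma .$$
Every reflection in $\Gamma$ has a fixed point on $F$.

**Lemma 5.1.** *Let $H\subset\Gamma$ be the stabilizer of a point. Suppose that it is generated by reflections $s_1,\dots,s_r$ whose root lines are independent, with span $V_1$. Then $H$ has a fixed point on $F$, and $\Lambda\cap V_1$ is generated by its intersections with the root lines of $H$.*

*Proof.* The fixed divisors of the $s_i$ in $F$ have independent directions, so they meet. Take a common point as the origin. Let $\tilde U$ be a small $H$-stable ball and $U=\tilde U/H$. Then $X_U$ is bimeromorphic over $U$ to $\bar X=(V\times\tilde U)/(\Lambda\rtimes H)$.

Let $U^\circ$ be the locus of rank at most 1. As $X$ is smooth and $\pi$ is equidimensional, $\pi_1(X_{U^\circ})=\pi_1(X_U)$. Resolving quotient singularities does not change $\pi_1$ [Kol, Thm. 7.8]. Hence $\pi_1(\bar X_{U^\circ})=\pi_1(\bar X)$.

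By [Arm], these two groups are the quotients of $\Lambda\rtimes H$ by the subgroups generated by elements having a fixed point over $U^\circ$ and over $U$, respectively. So the two subgroups coincide. The first is generated by pairs $(\lambda,s)$, with $s$ a reflection and $\lambda$ in its root line. The second contains $(\lambda,s_1\cdots s_r)$ for every $\lambda\in\Lambda\cap V_1$, since $s_1\cdots s_r$ fixes no nonzero vector of $V_1$. ∎

In the situation of Proposition 3.1, call $t\in T_i$ a *cone point* if $\kappa_t>0$. There are at least three on each $T_i$.

**Lemma 5.2.** *In Proposition 3.1, $\bar\Gamma$ is $\mathfrak S_n$, acting by permutation of the factors.*

*Proof.* The quotient $(\prod T_i)/\bar\Gamma$ is $\mathbb P^n$. So $\bar\Gamma$ and all its point stabilizers are generated by reflections. No nontrivial element acts on one factor only. Hence every reflection has the form $(z_i,z_j)\mapsto(\gamma z_j,\gamma^{-1}z_i)$, and $\bar\Gamma\to\mathfrak S_n$ is onto. If each transposition lifts to only one reflection, these lifts satisfy the relations of $\mathfrak S_n$, and we are done. Assume otherwise, and let $R$ be the kernel.

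An element of $R$ has determinant 1 at each of its fixed points, being a product of an even number of reflections there. Each nontrivial entry has two fixed points on $\mathbb P^1$, with inverse eigenvalues. So the nontrivial entries are involutions, and their number is even.

Two reflections over $(12)$ have product $(\gamma,\gamma,1,\dots,1)$, after identifying $T_1$ with $T_2$ by one of them. Let $z,z'$ be the fixed points of $\gamma$. The point $(z,z',\text{general})$ has nontrivial stabilizer, so it is fixed by a third reflection over $(12)$. This gives $(\gamma',\gamma',1,\dots,1)\in R$ with $\gamma'z'=z$. If $n\ge3$, conjugate this element by a reflection over $(23)$ and multiply by $(\gamma,\gamma,1,\dots,1)$. The result has three nontrivial entries, which is impossible.

So $n=2$, and $R$ is a Klein four-group in $\mathrm{PGL}_2$. The map $T_1\times T_2\to\mathbb P^2$ has degree 8, and pulls $\mathcal O(1)$ back to $\mathcal O(2,2)$. It is simply ramified along four curves of class $(1,1)$, so its branch curve has degree 4.

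Some cone point is special, with $\kappa_t\le1/3$. Since $\sum\kappa_t=2$, there are cone points $t,t'$ in different $R$-orbits. The point $(t,t')$ is fixed by no reflection of $\bar\Gamma$. Its lifts therefore have stabilizer $\mu_m\times\mu_{m'}$ in $\Gamma$, and $F=E_1\times E_2$ by Lemma 5.1. For the product principal polarization, $\delta_i=2$ on the quartic branch curve and $\delta_i=1$ elsewhere. Now (4.4) gives $\tau=2$, with $d=1$. This contradicts (4.6). ∎

*Proof of Theorem 1.1.* We may assume $n\geq2$. Let $Q$ be the root lattice $A_n$. If $Y$ is an abelian torsor, then $G$ acts on it without translations and $Y/G=\mathbb P^n$. By the classification of Auffarth, Lucchini Arteche and Quezada, in the form recalled in [KLM, §5], such an action has a fixed point whenever its quotient is smooth with the rational cohomology of $\mathbb P^n$. Moreover, for some elliptic curve $E'$, it is one of the following:

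- $\mu_m^n\rtimes\mathfrak S_n$ acting on $(E')^n$, with $m\ge2$;
- $\mathfrak S_{n+1}$ acting on $E'\otimes Q$;
- the Pauli group $G(4,2,2)$, with $n=2$.

*The Hilbert scheme case.* We treat the first action together with the situation of Lemma 5.2. In both, $B=T^n/\mathfrak S_n$, where $T=\mathbb D/\Gamma_1\cong\mathbb P^1$ and $\sum\kappa_t=2$. Choose cone points $t\ne t'$.

Lemma 5.1 at $(t,t',\text{general})$ shows that the intersection of $\Lambda$ with each coordinate plane is the sum of its intersections with the two axes. The same lemma at $(t,\dots,t)$ shows that $\Lambda$ is generated by vectors in root lines, and each root line lies in a coordinate plane. Hence $F=E_1\times\dots\times E_n$.

The affine action of $\Gamma$ on $F$ permutes these factors. A reflection has a fixed point on $F$, so it acts trivially on each factor orthogonal to its root line. Each $\Gamma_i$ is generated by reflections, as $T\cong\mathbb P^1$. So $\Gamma_i$ acts only on the $i$-th factor $E_i\times\mathbb D$, and a reflection over a transposition acts only on the two factors that it exchanges. Therefore
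$$(F\times\mathbb D^n)/\Gamma=\operatorname{Sym}^n\bar S,\qquad\bar S=(E_1\times\mathbb D)/\Gamma_1 .$$
The surface $\bar S$ is projective, since $\Gamma_1$ acts on $E_1$ through a finite group. Its minimal model $S\to T$ has no multiple fibers, because each inertia group has a fixed point on $E_1$. Its Euler number is $12\sum\kappa_t=24$. So $S$ is a K3 surface, and $\pi$ is birational to $S^{[n]}\to\mathbb P^n$.

*The Kummer case.* Write $E'=\mathbb C/\Lambda'$, so that $\Gamma=(\Lambda'\otimes Q)\rtimes\mathfrak S_{n+1}$. By Lemma 5.1 at the origin, $F=E\otimes Q$ for an elliptic curve $E$, with the linear action of $\mathfrak S_{n+1}$. The lattice $\Lambda'\otimes Q$ acts on $F$ by translations, through an equivariant homomorphism $\rho$ with finite image.

For a root $\alpha\in Q$, the element $(\lambda\otimes\alpha)s_\alpha$ is a reflection, so it has a fixed point on $F$. This means that $\rho(\lambda\otimes\alpha)\in E\otimes\alpha$. By equivariance, $\rho=\rho_0\otimes\mathrm{id}$ for some $\rho_0:\Lambda'\to E$. Using $\rho_0$, form the abelian surface $A=(E\times\mathbb C)/\Lambda'$, which maps onto $E'$. Then
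$$(F\times\mathbb C^n)/\Gamma=(A\otimes Q)/\mathfrak S_{n+1},$$
and $\pi$ is birational to $\mathrm{Kum}_n(A)\to\mathbb P^n$.

*The Pauli group.* We adapt the argument of [KLM, §5]. The cover $\hat Y\to Y$ is étale by Lemma 4.1. So $W=(F\times\hat Y)/\ker(\hat G\to G)$ is an abelian torsor, and $W/G$ has a symplectic resolution by [KLM, Prop. 5.1]. Let $F_0\subset W$ be the fiber over a fixed point of $Y$. By [Ver], the stabilizer of each point of $F_0$ acts on $V$ as a reflection group. So $F_0/G$ is smooth, and it has the rational cohomology of $\mathbb P^2$ [KLM, §2].

The classification above then gives a $G$-fixed point in $F_0$. There $W/G$ has the singularity $(V\oplus V^*)/G(4,2,2)$, which has no symplectic resolution [Bel]. So this case does not occur. ∎
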